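\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Energy transfer and breaking for internal gravity waves of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inviscid Boussinesq system has exact time-periodic solutions depending on one space variable: plane internal waves, standing waves and wave beams. We prove that all of them are unstable, whatever their amplitude, profile and direction. Each one has growing Floquet modes at every sufficiently short wavelength. Under suitable arbitrarily small smooth perturbations it loses a fixed amount of energy, and under others it overturns with arbitrarily large vorticity. The proofs rest on a Hill equation whose first instability interval never closes. The results also apply to inertial waves in a rotating fluid.\par\noindent
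{\bf R\'esum\'e:} Nous montrons que toutes les ondes internes unidirectionnelles du syst\`eme de Boussinesq non visqueux sont instables, lin\'eairement et non lin\'eairement, et qu'elles peuvent d\'eferler sous l'effet de perturbations r\'eguli\`eres arbitrairement petites. Les preuves reposent sur une \'equation de Hill dont le premier intervalle d'instabilit\'e ne se ferme jamais.
\end{abstract}

\section{Introduction}

In 1967, Hasselmann \cite{has} observed that a small wave is unstable when its frequency and wave vector are the sums of those of two other waves. Internal gravity waves admit such pairs. The resulting \emph{parametric subharmonic instability} is regarded as one of the main ways in which they pass energy to small scales \cite{djov}. The simplest model is the two-dimensional inviscid Boussinesq system. With the buoyancy frequency normalized to one, it reads
\begin{equation}\label{bous}
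\partial_tu+u\cdot\nabla u+\nabla\Pi=b\,\e,\qquad \partial_tb+u\cdot\nabla b+u\cdot\e=0,\qquad {\rm div}\,u=0.
\end{equation}
Here $u$ is the velocity, $\Pi$ the pressure, $\e$ the upward unit vector, and $b$ the deviation of the buoyancy from a linear profile. The stratification is \emph{overturned}, with heavy fluid above light fluid, where $1+\e\cdot\nabla b<0$.

Hasselmann's argument is perturbative, whereas \eqref{bous} has exact waves of any amplitude and any profile \cite{ta}. Are any of them stable? Since the work of Mied \cite{mied} and Drazin \cite{drazin}, expansions and numerical computations have indicated that the sinusoidal ones never are; see also the short-wave studies \cite{gm,ma}, and \cite{lf} for rotating fluids. For localized beams the picture is less clear. The weakly nonlinear analysis of Karimi and Akylas \cite{ka} finds no instability for a general localized profile, because the secondary waves leave the beam before they can grow. Computations at finite amplitude do find instabilities \cite{ot}. To our knowledge, the only rigorous result is due to Bianchini, Maspero and Pasquali \cite{bmp}, who proved linear instability for sinusoidal waves of small amplitude.

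We answer the question for all amplitudes and all profiles, both linearly and nonlinearly. The approach is borrowed from the study of a nonlinear beam by Battisti, Berchio, Ferrero and Gazzola \cite{bbfg}. There, a solution with a single mode is known exactly at every energy, and a second, small mode obeys a Hill equation driven by the first. Qualitative properties of that equation then decide whether energy is transferred, with no smallness assumption. In a stratified fluid the second mode is a short wave, labelled by the slope of its crests. The slope varies continuously, so a resonant one is always available. The difficulty is that the corresponding instability interval might reduce to a point. Theorem \ref{thill} shows that this never happens.

From there we obtain growing Floquet modes (Theorem \ref{tlin}), a transfer of energy in the nonlinear equation (Theorem \ref{tenergy}), and wave breaking (Theorem \ref{tbreak}). In particular, without viscosity the protection found in \cite{ka} fails for short enough perturbations. Since the wave may be arbitrarily small, a stably stratified fluid at rest can be overturned by perturbations that are arbitrarily small in any Sobolev norm (Corollary \ref{rest}). For comparison, we mention the long-time stability of the rest state in the whole plane \cite{ew}, the growth of gradients near a stratified Couette flow \cite{bbcd}, and the formation of small scales under symmetry assumptions \cite{kpy}.

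Several of our tools have a long history. The short-wave reduction goes back to \cite{fv,lh}. By itself it does not produce eigenvalues, and we find them with a determinant, in the spirit of the trace arguments used to detect resonances \cite{sj}. Theorem \ref{tenergy} follows Grenier's scheme \cite{gre}. Theorem \ref{tbreak} uses the fact that a transverse plane wave does not interact with itself \cite{cc}, as in large-amplitude geometric optics \cite{cgm}.

\section{Nonlinear modes}

Choose Cartesian coordinates $(x,y)$ such that the wave depends only on $y$. Orient them so that $\e=(\cos\theta,\sin\theta)$ with $0\le\theta<\pi/2$. The excluded angle $\pi/2$ corresponds to steady horizontal shear flows, which are not waves. Put
$$\sigma=\cos\theta,\qquad\gamma=\tan\theta\ge0,\qquad T_0=2\pi/\sigma .$$
The domain is $\Omega=(\R/L\Z)\times G$, where $L>0$ is arbitrary and $G$ is either $\R$ or a circle $\R/\ell\Z$. If $G$ is a circle, all fields are taken with zero mean over $\Omega$; this condition is preserved by \eqref{bous}. A bar denotes the average in $x$. In both cases $\overline{u_2}=0$.

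Let $\mathbb P$ be the Leray projection, acting on the velocity components. For $W=(u,b)$, system \eqref{bous} becomes
\begin{equation}\label{abs}
\partial_tW=\mathcal L_0W+Q(W,W),\qquad \mathcal L_0W=\mathbb P(b\,\e,-u\cdot\e),\qquad Q(W,W')=-\mathbb P(u\cdot\nabla W').
\end{equation}
The operator $\mathcal L_0$ is skew-adjoint and commutes with derivatives, and the energy $\frac12\|W\|^2_{L^2}$ is conserved. ``Smooth'' will mean ``in $H^\infty=\bigcap_kH^k$''. By the classical energy method \cite[Chapter 3]{mb}, a smooth datum generates a unique smooth solution, which continues as long as its $H^3$ norm is bounded.

\begin{definition}
Let $Z\in H^\infty(G;\mathbb C)$, $Z\not\equiv0$, with zero mean if $G$ is a circle. Put $D(t,y)=\re(Z(y)e^{-i\sigma t})$. The {\bf nonlinear mode} with profile $Z$ is
$$W_*:\qquad u=(U,0),\quad U=\partial_tD,\qquad b=-\sigma D .$$
\end{definition}

The nonlinear terms vanish on $W_*$, which is therefore a $T_0$-periodic solution of \eqref{bous}. The choices $Z=Ae^{iky}$ and $Z=A\cos ky$ give travelling and standing waves, and $G=\R$ gives beams. A wave on $\R^2/2\pi\Z^2$ with wave vector $\mathbf k\in\Z^2$ is covered by $L=\ell=2\pi/|\mathbf k|$, because every function on this $\Omega$ defines a function on $\R^2/2\pi\Z^2$.

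The function $D$ is the displacement of the fluid particles. We write
$$s(t,y)=\partial_yD(t,y)$$
for the shear that it produces. Note that $Z'\not\equiv0$. From now on, $W_*$ is an arbitrary nonlinear mode.

\section{Stability of the nonlinear modes}

\subsection{Linear stability}

Write $W=W_*+w$ with $w=(v,\beta)$, and let $\omega=\partial_yv_1-\partial_xv_2$. For divergence-free $v$, system \eqref{bous} is equivalent to
\begin{equation}\label{pert}
\begin{aligned}
(\partial_t+U\partial_x)\omega+s_{ty}v_2-\sigma(\beta_y-\gamma\beta_x)&=-v\cdot\nabla\omega,\\
(\partial_t+U\partial_x)\beta+\sigma v_1+\sigma(\gamma-s)v_2&=-v\cdot\nabla\beta,\\
\partial_t\overline{v_1}-\sigma\overline\beta&=-\partial_y\overline{v_1v_2}.
\end{aligned}
\end{equation}
The linearized system is obtained by dropping the right-hand sides.

For $\eta\in\R$, the phase $x-D+\eta y$ is transported by the mode. Its gradient is $(1,m)$, where $m=\eta-s(t,y)$. Insert $\big(\frac{m\zeta}{1+m^2},\frac{-\zeta}{1+m^2},\beta\big)e^{i\kappa(x-D+\eta y)}$ in the linearized system and keep the leading terms as $\kappa\to\infty$. This gives the Hill system
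\begin{equation}\label{hill}
\dot\zeta=\sigma(m-\gamma)\beta,\qquad\dot\beta=-\frac{\sigma(\eta-\gamma)}{1+m^2}\,\zeta ,
\end{equation}
in which $y$ and $\eta$ are parameters. It is real and traceless, so its two multipliers have product one and are either real or unimodular. Let $e^{T_0\mu(y,\eta)}$ be the larger of their moduli.

\begin{theorem}\label{thill}
For every $y$ with $Z'(y)\ne0$ there is $\eta>\gamma$ such that \eqref{hill} has a multiplier smaller than $-1$. In particular, $\mu_*:=\sup_{y,\eta}\mu(y,\eta)>0$.
\end{theorem}

\begin{definition}
A {\bf Floquet mode} with wave number $\kappa\in\frac{2\pi}L\N$ is a nonzero smooth solution $e^{i\kappa x}\hat w(t,y)$ of the linearized system such that $\hat w(t+T_0,\cdot)=z\hat w(t,\cdot)$ for some $z\in\mathbb C$. Its {\bf growth rate} is $T_0^{-1}\log|z|$.
\end{definition}

\begin{theorem}\label{tlin}
Let $0<\mu<\mu_*$. For every sufficiently large $\kappa\in\frac{2\pi}L\N$, there is a Floquet mode with wave number $\kappa$ and growth rate greater than $\mu$.
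\end{theorem}

\subsection{Transfer of energy}

The next statement gives instability in the energy norm. It also shows that the solution moves away from the whole family of $x$-independent flows.

\begin{theorem}\label{tenergy}
There are a smooth $w^0$ and constants $c,C>0$ with the following property. For all small $\delta>0$, the solution of \eqref{bous} with datum $W_*(0)+\delta w^0$ stays smooth up to a time $T\le C\log(1/\delta)$ at which
$$\|W(T)-\overline W(T)\|_{L^2}\ge c .$$
\end{theorem}

Since the total energy is conserved, the $x$-independent part of the flow has then lost at least $c^2/2-O(\delta)$ of its energy.

\subsection{Breaking}

Shorter perturbations produce arbitrarily large gradients while carrying very little energy.

\begin{theorem}\label{tbreak}
Let $k\ge3$ be an integer and let $K>0$. There is $C>0$ such that, for all small $\delta>0$, system \eqref{bous} has a smooth solution $W=(u,b)$ on an interval $[0,T]$, $T\le C\log(1/\delta)$, satisfying
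$$\|W(0)-W_*(0)\|_{H^k}\le\delta,\qquad\sup_{0\le t\le T}\|W(t)-W_*(t)\|_{L^\infty}\le\delta,$$
$$\|{\rm curl}\,u(T)\|_{L^\infty}\ge K,\qquad\inf_\Omega\big(1+\e\cdot\nabla b(T)\big)\le-K .$$
\end{theorem}

Applying this to a mode whose $H^k$ norm is at most $\delta/2$, we obtain

\begin{corollary}\label{rest}
For all $k\in\N$ and $\delta,K>0$, there is a smooth solution of \eqref{bous} with $\|W(0)\|_{H^k}\le\delta$ that satisfies, at some later time, $\|{\rm curl}\,u\|_{L^\infty}\ge K$ and $\inf(1+\e\cdot\nabla b)\le-K$.
\end{corollary}

\subsection{The rotating case}

Consider the three-dimensional Euler equations in a rotating frame,
\begin{equation}\label{rot}
\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\mathbf f\times\mathbf u+\nabla\Pi=0,\qquad{\rm div}\,\mathbf u=0,\qquad\mathbf f=(\sin\theta,-\cos\theta,0).
\end{equation}
For $\mathbf u=(u_1,u_2,b)$ independent of the third coordinate, \eqref{rot} is exactly \eqref{bous}. This is the classical analogy between rotation and stratification, and it turns the nonlinear modes into inertial waves. Hence we have

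\begin{corollary}
On $\Omega\times(\R/\Z)$, every inertial wave $(\partial_tD,0,-\sigma D)$ of \eqref{rot} is unstable in the sense of Theorems \ref{tlin} and \ref{tenergy}. Near any such wave, and near the rigid rotation $\mathbf u=0$, there are perturbations arbitrarily small in $H^k$ that develop arbitrarily large vorticity.
\end{corollary}

We do not treat viscosity, or rotation and stratification acting together. We also leave open whether a single solution starting near rest can have unbounded vorticity.

\section{Proof of Theorem \ref{thill}}

Put $a=|Z'(y)|>0$ and $\tau=\sigma t-\arg Z'(y)$, so that $m=\eta-a\cos\tau$. For $\eta>\gamma$, system \eqref{hill} is equivalent to the following equation for $f=\beta$:
\begin{equation}\label{sl}
(pf')'+qf=0,\qquad p=1+m^2,\qquad q=(\eta-\gamma)(m-\gamma).
\end{equation}
Let $f_1,f_2$ be the solutions with $(f_1,pf_1')(0)=(1,0)$ and $(f_2,pf_2')(0)=(0,1)$. The coefficients are even and $2\pi$-periodic. Therefore half the trace of the monodromy matrix is (see \cite[Chapter 1]{mw})
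\begin{equation}\label{disc}
2p(\pi)f_1(\pi)f_2'(\pi)-1 .
\end{equation}
It suffices to find $\eta>\gamma$ with $f_1(\pi)>0>f_2'(\pi)$.

If $\eta=\gamma$, then $f_1\equiv1$. As $\eta\to+\infty$, both $p/\eta^2$ and $q/\eta^2$ tend to $1$ uniformly, so $f_1\to\cos\tau$. Hence there is a least $\eta_1>\gamma$ for which $f_1$ has a zero in $[0,\pi]$.

Take $\eta=\eta_1$. Then $f_1\ge0$ on $[0,\pi]$ and its zeros are simple. Thus $f_1>0$ on $[0,\pi)$, $f_1(\pi)=0$ and $f_1'(\pi)<0$. Since $(f_2/f_1)'=1/(pf_1^2)$, also $f_2>0$ on $(0,\pi)$. We use the Sonin-type function
$$\mathcal E=p^2f_1'f_2'+pqf_1f_2,\qquad\text{which satisfies}\qquad\mathcal E'=(pq)'f_1f_2 .$$

On $[0,\pi]$ the function $q$ is increasing, and $q(\pi)>0$. Let $\tau_0<\pi$ be the first point at which $q\ge0$. If $\tau_0=0$, then $\mathcal E(\tau_0)=0$. If $\tau_0>0$, then $q(\tau_0)=0$ and both $pf_j'$ increase on $[0,\tau_0]$, so $\mathcal E(\tau_0)\ge0$.

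On $(\tau_0,\pi)$ we have $m>\gamma\ge0$ and $m'>0$. It follows that $pq=(\eta-\gamma)(1+m^2)(m-\gamma)$ has positive derivative there. Consequently
$$p(\pi)^2f_1'(\pi)f_2'(\pi)=\mathcal E(\pi)>0,$$
which gives $f_2'(\pi)<0$. For $\eta$ slightly smaller than $\eta_1$ we then have $f_1(\pi)>0>f_2'(\pi)$, and \eqref{disc} is less than $-1$.\qed

\section{Proof of Theorem \ref{tlin}}\label{slin}

\noindent\emph{Step 1: the equation for one wave number.} Put $h=1/\kappa$. On $L^2(G)$ consider the operators
$$\hat\eta=-ih\partial_y,\qquad\hat m=\hat\eta-s=e^{iD/h}\hat\eta\,e^{-iD/h},\qquad R_\pm=(\hat m\pm i)^{-1},\qquad R^0_\pm=(\hat\eta\pm i)^{-1}.$$
The resolvents have norm at most one. A perturbation with wave number $\kappa$ and divergence-free velocity has the form $e^{i\kappa(x-D)}(\hat m\phi,-\phi,\beta)$, where $\phi$ and $\beta$ depend on $(t,y)$. With $\zeta=(1+\hat m^2)\phi$, the linearized system reads
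$$\dot\zeta=\sigma(\hat m-\gamma)\beta-ihs_{ty}\phi,\qquad\dot\beta=-\sigma(\hat\eta-\gamma)\phi .$$
Set $\alpha=(\hat m+i)\phi$, so that $\|\alpha\|^2=\|\hat m\phi\|^2+\|\phi\|^2$ and $\zeta=(\hat m-i)\alpha$. Using $\partial_t\hat m=-s_t$ and $[R_-,s_t]=ihR_-s_{ty}R_-$, we obtain $\frac d{dt}(\alpha,\beta)=A_h(t)(\alpha,\beta)$, where
\begin{equation}\label{Ah}
A_h(t)=\begin{pmatrix}s_tR_-+ihR_-s_{ty}(R_--R_+)&\sigma+\sigma(i-\gamma)R_-\\ -\sigma+\sigma(i+\gamma-s)R_+&0\end{pmatrix}.
\end{equation}
On $L^2(G;\mathbb C^2)$ this operator is bounded and Lipschitz in $t$, uniformly in $h$. Let $\Phi_h(t,t')$ be its propagator and let $\M_h=\Phi_h(T_0,0)$.

A superscript $0$ will refer to the case $Z=0$. The operator $A_h^0$ is a skew-adjoint Fourier multiplier, so $\M^0_h$ is unitary. Since $R_\pm=R^0_\pm+R_\pm sR^0_\pm$, each entry of $A_h-A^0_h$ is a finite sum of terms
\begin{equation}\label{terms}
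B_h\,f(t,y)\,R^0_\pm,\qquad f\in\{s,s_t,s_{ty}\}.
\end{equation}
Here $B_h$ is a product of constants, of $h$, of $R_\pm$, and of multiplications by these same functions. Moreover
\begin{equation}\label{duh}
V_h:=\M_h-\M_h^0=\int_0^{T_0}\Phi_h(T_0,t)\big(A_h(t)-A^0_h\big)e^{tA_h^0}\,dt .
\end{equation}
The Hilbert--Schmidt norm of $fR_\pm^0$ is at most $Ch^{-1/2}\|f\|_{L^2}$. Hence $\|V_h\|_{\HS}\le Ch^{-1/2}$.

In \eqref{Ah}, replace $R_\pm$ by $(m\pm i)^{-1}$ and drop the term containing $h$. This defines a matrix $A(t,y,\eta)$. Let $M(y,\eta)$ be its monodromy matrix, and put $V=M-M^0$. The substitution $\zeta=(m-i)\alpha$ turns the system generated by $A$ into \eqref{hill}. So the eigenvalues of $M$ are the multipliers of \eqref{hill}. The matrix $M^0$ is unitary, and its difference from $M$ satisfies $|V|\le C|Z'(y)|/(1+|\eta|)$, where $|\cdot|$ is the operator norm. In particular $V\in L^2\cap L^\infty(G\times\R)$.

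\smallskip\noindent\emph{Step 2: traces as $h\to0$.} For a matrix-valued $\chi\in C_c^\infty(G\times\R)$, let $\chi(y,\hat\eta)$ be its left quantization, recalled in the Appendix. For $\chi\in L^2(G\times\R)$, write $S_h\sim\chi$ if
$$\lim_{j\to\infty}\ \limsup_{h\to0}\ h^{1/2}\|S_h-\chi_j(y,\hat\eta)\|_{\HS}=0$$
whenever $\chi_j\in C_c^\infty$ and $\chi_j\to\chi$ in $L^2$. By Proposition \ref{quant}, it is enough to check this for one such sequence. The same proposition gives
\begin{equation}\label{trace}
S_h\sim\chi,\quad S_h'\sim\chi'\quad\Longrightarrow\quad h\Tr(S_hS_h')\to\frac1{2\pi}\iint\tr(\chi\chi')\,dy\,d\eta .
\end{equation}
Also $f(y)g(\hat\eta)\sim fg$ if $f\in H^\infty(G)$ and $g$ is continuous and $O(1/(1+|\eta|))$.

Say that a uniformly bounded family $B_h$ \emph{acts as} a bounded function $B$ if $S_h\sim\chi$ implies $B_hS_h\sim B\chi$. It suffices to test this on $S_h=\chi(y,\hat\eta)$ with $\chi\in C_c^\infty$. The property is preserved by sums, by products, and by limits that are uniform in $h$.

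Multiplication by a bounded smooth function $f(y)$ acts as $f$. The resolvent $R_\pm$ acts as $(m\pm i)^{-1}$. Indeed, with $\chi_1=\chi/(m\pm i)$ one has exactly
$$R_\pm\,\chi(y,\hat\eta)=\chi_1(y,\hat\eta)+ihR_\pm(\partial_y\chi_1)(y,\hat\eta).$$
Hence $A_h(t)$ acts as $A(t)$. Expanding in the Dyson series and approximating its integrals by Riemann sums, we find that $\Phi_h$ acts as the propagator of $A$. In particular $V_h$ acts as $V$.

By \eqref{terms}, the integrand in \eqref{duh} is Lipschitz in $t$ for the norm $h^{1/2}\|\cdot\|_{\HS}$, uniformly in $h$. Each of its terms is an acting family applied to an operator $f(y)g(\hat\eta)$. Riemann sums therefore give $V_h\sim V$.

For $|z|>1$ define
$$K_h(z)=(z-\M^0_h)^{-1}V_h,\qquad K(z)=(z-M^0)^{-1}V .$$
By the Neumann series, $K_h(z)$ acts as $K(z)$ and $K_h(z)\sim K(z)$. Then \eqref{trace} yields
\begin{equation}\label{powers}
h\Tr K_h(z)^j\to\frac1{2\pi}\iint\tr K(z)^j\qquad(j\ge2).
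\end{equation}

\smallskip\noindent\emph{Step 3: existence of an eigenvalue.} We have $z-\M_h=(z-\M_h^0)(I-K_h(z))$. By Proposition \ref{det}, the zeros of $\det_2(I-K_h(z))$ in $|z|>1$ are therefore eigenvalues of $\M_h$.

Put $\rho=e^{\mu T_0}$. Suppose that, along a sequence $h\to0$, no eigenvalue has modulus greater than $\rho$. Then
$$F_h(z)=h\log{\det}_2\big(I-K_h(z)\big)=\sum_{n\ge1}F_{h,n}z^{-n}$$
is holomorphic for $|z|>\rho$ and vanishes at infinity. Moreover $\re F_h\le\frac h2\|K_h\|_{\HS}^2\le C$ there, with $C$ independent of $h$. Carath\'eodory's inequality gives
\begin{equation}\label{cara}
|F_{h,n}|\le2C\rho^n .
\end{equation}

On a large circle $|z|=R$ we have $\|K_h\|\le1/2$, and so $h|\Tr K_h^j|\le C2^{-j}$. By \eqref{powers}, $F_h$ converges boundedly on this circle to
$$-\frac1{2\pi}\iint\sum_{j\ge2}\frac{\tr K(z)^j}j=\frac1{2\pi}\iint\Big(\log\frac{\det(z-M)}{\det(z-M^0)}+\tr K(z)\Big)=-\frac1{2\pi}\sum_{n\ge1}\frac{c_n}{nz^n},$$
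where
$$c_n=\iint\tr\big[M^n-(M^0)^n-n(M^0)^{n-1}V\big]\,dy\,d\eta .$$
Thus \eqref{cara} implies $|c_n|\le Cn\rho^n$.

We now bound $\re c_n$ from below for even $n$. Fix $\rho_1$ with $\rho<\rho_1<e^{\mu_*T_0}$.

On the set $\{|V|\le\rho-1\}$, expand $M^n=(M^0+V)^n$. The integrand is the trace of the sum of the products containing at least two factors $V$, so its modulus is at most $n^2|V|^2\rho^n$. This set contributes $O(n^2\rho^n)$.

The set $\{|V|>\rho-1\}$ has finite measure, and the last two terms of the integrand are $O(n)$ on it. The eigenvalues of $M$ are real or unimodular, so $\tr M^n\ge-2$ everywhere. Finally, $\tr M^n\ge\rho_1^n$ on the nonempty open set where $e^{T_0\mu(y,\eta)}>\rho_1$, and this set is contained in $\{|V|>\rho-1\}$.

Altogether $\re c_n\ge c\rho_1^n-Cn^2\rho^n$ for some $c>0$, a contradiction. So for all small $h$ the operator $\M_h$ has an eigenvalue $z$ with $|z|>\rho$.

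\smallskip\noindent\emph{Step 4: regularity.} Fix $h$. By \eqref{terms} and \eqref{duh}, both $A_h(t)-A_h^0$ and $V_h$ map $H^k$ boundedly into $H^{k+1}$. An eigenvector $\mathbf a$ with eigenvalue $|z|>1$ satisfies $\mathbf a=(z-\M_h^0)^{-1}V_h\mathbf a$, so it is smooth. It generates the required Floquet mode.\qed

\section{Bounds for the linearized and the nonlinear flow}

Let $\mathcal L(t)w=\mathcal L_0w+Q(W_*,w)+Q(w,W_*)$ be the linearized operator. For $\kappa>0$, let $\mu_\kappa\ge0$ be such that $e^{\mu_\kappa T_0}$ is the larger of $1$ and the spectral radius of $\M_{1/\kappa}$. Put $\Lambda=\sup_\kappa\mu_\kappa$. This number is finite because $A_h$ is uniformly bounded, and it is positive by Theorem \ref{tlin}.

\begin{lemma}\label{llin}
If $\mu_\kappa>0$, there is a Floquet mode with wave number $\kappa$ and growth rate $\mu_\kappa$.

Let $\lambda>\Lambda$. Let $F=\mathbb PF$ contain finitely many wave numbers in $x$, and assume $\|F(t)\|_{H^k}\le C_ke^{\lambda t}$ for all $k$ and $t\ge0$. Then the solution of $\partial_tw=\mathcal L(t)w+F$, $w(0)=0$, satisfies bounds of the same form.
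\end{lemma}

\begin{proof}
The operator $\M_h$ is a compact perturbation of a unitary operator. Its spectrum outside the closed unit disc thus consists of eigenvalues, and Step 4 above applies. This proves the first claim.

For the second, treat each wave number separately. For $\kappa=0$ the homogeneous system is $\partial_tv_1=\sigma\beta$, $\partial_t\beta=-\sigma v_1$, which preserves every $H^k$ norm. Negative wave numbers reduce to positive ones by conjugation.

Let $\kappa>0$. The change of unknowns to $(\alpha,\beta)$ is periodic in time and is an isomorphism on each $H^k$. For $\Lambda<\lambda'<\lambda$ we have $\|\Phi_h(t,t')\|\le Ce^{\lambda'(t-t')}$ when $t\ge t'$, which gives the bound for $k=0$. To pass from $k$ to $k+1$, regard $(A_h-A_h^0)(\alpha,\beta)$ as an additional forcing term. It is $O(e^{\lambda t})$ in $H^{k+1}$, and $e^{tA_h^0}$ is unitary on that space.
\end{proof}

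The next lemma is the usual energy estimate, written at a length scale $h$.

\begin{lemma}\label{lstab}
There is $C_0$, depending only on $\Omega$, with the following property. Let $0<h\le1$. Let $\widetilde W=\mathbb P\widetilde W$ be smooth on $[0,T]$, with
$$\|\partial^\nu\widetilde W\|_{L^\infty}\le\Gamma h^{1-|\nu|}\qquad(1\le|\nu|\le4)$$
for space derivatives $\partial^\nu$. Put $\mathcal R=\partial_t\widetilde W-\mathcal L_0\widetilde W-Q(\widetilde W,\widetilde W)$ and
$$d(t)=C_0h^{-3}\int_0^te^{C_0(1+\Gamma)(t-t')}\|\mathcal R(t')\|_{H^3}\,dt' .$$
If $d(T)<1$, the solution of \eqref{abs} with datum $\widetilde W(0)$ is smooth on $[0,T]$, and $\|W(t)-\widetilde W(t)\|_{W^{1,\infty}}+\|W(t)-\widetilde W(t)\|_{L^2}\le d(t)$.
\end{lemma}

\begin{proof}
The difference $E=W-\widetilde W$ solves
$$\partial_tE=\mathcal L_0E+Q(\widetilde W,E)+Q(E,\widetilde W)+Q(E,E)-\mathcal R .$$
Use the norm $\|E\|_h^2=\sum_{|\nu|\le3}\|(h\partial)^\nu E\|_{L^2}^2$. The term $\mathcal L_0E$ and the top-order transport terms do not contribute to its derivative. The Leibniz rule controls the remaining terms containing $\widetilde W$, and the standard commutator estimate \cite[Chapter 3]{mb} controls $Q(E,E)$. We get
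$$\frac d{dt}\|E\|_h\le C\big(\Gamma+\|\nabla E\|_{L^\infty}\big)\|E\|_h+C\|\mathcal R\|_{H^3}.$$
Also $\|E\|_{W^{1,\infty}}+\|E\|_{H^3}\le Ch^{-3}\|E\|_h$. Gronwall's lemma applies as long as $\|\nabla E\|_{L^\infty}\le1$, and a continuity argument extends the bound to $[0,T]$.
\end{proof}

\section{Proof of Theorem \ref{tenergy}}

Choose $\kappa$ with $\mu:=\mu_\kappa>\Lambda/2$. Let $w_1$ be the real part of a Floquet mode with this wave number and growth rate. Then
$$\overline{w_1}=0,\qquad\|w_1(t)\|_{L^2}\ge c_1e^{\mu t},\qquad\|w_1(t)\|_{H^k}\le C_ke^{\mu t}.$$
For $j\ge2$, solve successively
$$\partial_tw_j=\mathcal L(t)w_j+\sum_{i=1}^{j-1}Q(w_i,w_{j-i}),\qquad w_j(0)=0 .$$
Each $w_j$ has finitely many wave numbers. Since $j\mu>\Lambda$, induction and Lemma \ref{llin} give $\|w_j(t)\|_{H^k}\le C_{j,k}e^{j\mu t}$.

Let $\Gamma-1$ bound the space derivatives of $W_*$ of orders one to four. Fix $n$ with $(n+1)\mu>C_0(1+\Gamma)$, and set
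$$\widetilde W=W_*+\sum_{j=1}^n\delta^jw_j,\qquad r(t)=\delta e^{\mu t}.$$
Let $r_0>0$ be small and independent of $\delta$. As long as $r\le r_0$, the field $\widetilde W$ satisfies the hypothesis of Lemma \ref{lstab} with $h=1$, and $\|\mathcal R\|_{H^3}\le Cr^{n+1}$. By the choice of $n$, this gives $d(t)\le Cr(t)^{n+1}$.

At the time $T=\mu^{-1}\log(r_0/\delta)$ we therefore have
$$\|W(T)-\overline W(T)\|_{L^2}\ge c_1r_0-Cr_0^2\ge c_1r_0/2,$$
provided $r_0$ is small enough. The theorem follows with $w^0=w_1(0)$.\qed

\section{Proof of Theorem \ref{tbreak}}

\noindent\emph{Step 1: choice of the growing solution.} By Theorem \ref{thill}, we may fix $y_0$ and $\eta>\gamma$ such that \eqref{hill} has a multiplier $-e^{\mu_0T_0}$ with $\mu_0>0$. From now on $\eta$ is fixed, and $\mu(y)=\mu(y,\eta)$. For $y$ in a closed interval $I$ centred at $y_0$, system \eqref{hill} has a real solution
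$$e^{\mu(y)t}\big(P_1(t,y),P_2(t,y)\big)\neq0,\qquad P_j(t+T_0,y)=-P_j(t,y),$$
which is smooth in $(t,y)$.

The functions $P_1$, $P_2$ and $1+\gamma m$ are analytic in $t$. None of them vanishes identically at $y=y_0$, because $\eta\ne\gamma$ and $m$ is not constant. So all three are nonzero at some point $(t_0,y_0)$ with $t_0\ge0$. Shrink $I$ so that they are nonzero on $\{t_0\}\times I$, and so that
$$\lambda:=\max_I\mu\le\mu_0\Big(1+\frac1{9k}\Big).$$
Fix a cutoff $0\le\chi\le1$, supported in the interior of $I$, with $\chi(y_0)=1$.

Let $K'$ be a large constant, to be chosen in terms of $K$. Let $h$ be small, with $1/h\in\frac{2\pi}L\N$. Let $T$ be the first time in $t_0+T_0\N$ at which $h^k\max_I(\chi e^{\mu T})\ge K'$. Writing $g(t)=h^ke^{\lambda t}$, we have on $[0,T]$
\begin{equation}\label{time}
h^k\chi e^{\mu t}\le e^{\lambda T_0}K',\qquad T\le\frac k{\mu_0}\log\frac1h+C,\qquad g(t)\le Ch^{-1/9}.
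\end{equation}
All constants below are independent of $h$.

\smallskip\noindent\emph{Step 2: equations for the profiles.} Introduce the fast variable $\xi=(x-D+\eta y)/h$. On functions of $(t,y,\xi)$, the operators $\partial_t+U\partial_x$, $h\partial_x$ and $h\partial_y$ of the original variables become $\partial_t$, $\partial_\xi$ and
$$\mathcal D=m\partial_\xi+h\partial_y .$$
We look for a perturbation of the form
\begin{equation}\label{ansatz}
v=\big(h\mathcal D\Psi+h^2\mathsf u,\ -h\Psi_\xi\big),\qquad\beta=h\Theta+h^2\mathsf b .
\end{equation}
The profiles $\Psi,\Theta$ are $2\pi$-periodic with zero mean in $\xi$, while $\mathsf u,\mathsf b$ depend only on $(t,y)$. All four are supported in $y\in I$.

The field $v$ is divergence free. Its vorticity is $\Xi+h^2\mathsf u_y$, where $\Xi=(\partial_\xi^2+\mathcal D^2)\Psi$. For any profile $f$,
$$v\cdot\nabla f=h\big(\{\Psi,f\}+\mathsf uf_\xi\big),\qquad\{\Psi,f\}=\Psi_yf_\xi-\Psi_\xi f_y .$$
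Thus the nonlinear terms carry a factor $h$ even when $\nabla v$ is of order one. Let $\mathcal O$ be the operator that removes the mean in $\xi$. System \eqref{pert} becomes
\begin{equation}\label{osc}
\begin{aligned}
\partial_t\Xi-\sigma(m-\gamma)\Theta_\xi&=h\big[s_{ty}\Psi_\xi+\sigma\Theta_y-\mathsf u\,\Xi_\xi-\mathcal O\{\Psi,\Xi+h^2\mathsf u_y\}\big],\\
\partial_t\Theta+\sigma(\eta-\gamma)\Psi_\xi&=-h\big[\sigma\Psi_y+\mathsf u\,\Theta_\xi+\mathcal O\{\Psi,\Theta+h\mathsf b\}\big],
\end{aligned}
\end{equation}
together with
\begin{equation}\label{mean}
\partial_t\mathsf u-\sigma\mathsf b=\partial_y\overline{\Psi_\xi\,\mathcal D\Psi},\qquad\partial_t\mathsf b+\sigma\mathsf u=\partial_y\overline{\Psi_\xi\,\Theta}.
\end{equation}

\smallskip\noindent\emph{Step 3: an approximate solution.} Write $\Psi=\sum_jh^j\Psi_j$, and similarly for the other profiles. Identify the explicit powers of $h$ in \eqref{osc}--\eqref{mean}, and put $\zeta_j=(1+m^2)\partial_\xi\Psi_j$.

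After integration of its first equation in $\xi$, the system \eqref{osc} at order $j$ says that $(\zeta_j,\Theta_j)$ solves \eqref{hill} with a forcing term. This term has zero mean in $\xi$, depends only on profiles of order less than $j$, and vanishes for $j=0$. Then \eqref{mean} determines $(\mathsf u_j,\mathsf b_j)$ from the oscillating profiles of order at most $j$. We take
\begin{equation}\label{lead}
(\zeta_0,\Theta_0)=h^k\chi(y)e^{\mu(y)t}(P_1,P_2)\cos\xi ,
\end{equation}
and zero initial data for all the other unknowns. Every $\Psi_j$ and $\Theta_j$ is a trigonometric polynomial in $\xi$. By \eqref{mean}, $\mathsf u_j$ and $\mathsf b_j$ have zero integral in $y$.

We claim that for every derivative $\partial$ in $(t,y,\xi)$ there is a constant $C$ such that
\begin{equation}\label{prof}
|\partial(\Psi_j,\Theta_j)|\le C(1+t)^Cg(1+g)^{2j},\qquad|\partial(\mathsf u_j,\mathsf b_j)|\le C(1+t)^Cg^2(1+g)^{2j}.
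\end{equation}
For $y\in I$ the multipliers of \eqref{hill} are uniformly separated. Hence its propagator from $t'$ to $t$ is $O(e^{\lambda(t-t')})$, and each derivative in $y$ costs only a power of $1+t$. This gives the first bound for $j=0$.

The first bound up to order $j$ implies the second at order $j$, because the left-hand side of \eqref{mean} generates a rotation. Suppose now that both bounds hold below order $j$. Apart from powers of $1+t$, the forcing at order $j$ and its derivatives are then at most
$$C\big(g+g^2+g^3\big)(1+g)^{2j-2}\le Cg(1+g)^{2j}.$$
Since $g$ is increasing and $e^{\lambda(t-t')}g(t')=g(t)$, Duhamel's formula gives the first bound at order $j$. Time derivatives are read off from the equations. This proves \eqref{prof}.

By \eqref{time} and \eqref{prof}, on $[0,T]$ we have
\begin{equation}\label{small}
h^j|\partial(\Psi_j,\Theta_j)|=O\big(h^{(6j-1)/8}\big),\qquad h^j|\partial(\mathsf u_j,\mathsf b_j)|=O\big(h^{(6j-2)/8}\big).
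\end{equation}
Truncate the four series after $j=N$. Let $\widetilde w$ be the resulting field \eqref{ansatz}, and put $\widetilde W=W_*+\widetilde w$.

The errors left in \eqref{osc}--\eqref{mean} are finite sums of terms of order greater than $N$. By \eqref{prof} and \eqref{time}, they are $O(h^{N/2})$ together with their derivatives. The velocity part of the residual $\mathcal R$ is recovered boundedly from the oscillating part of its curl and the $x$-average of its first component. Each derivative in the original variables costs at most $h^{-1}$. Hence
$$\|\mathcal R\|_{H^3}\le C_Nh^{N/2-3}.$$

By \eqref{time}, the leading profile \eqref{lead} and its $\xi$-derivatives are $O(K')$. By \eqref{small}, the terms with $j\ge1$ are $o(1)$, and so are $h\mathsf u$, $h\mathsf b$, and every term in which a $y$-derivative comes with its factor $h$. Therefore, for $h$ small depending on $N$,
$$\|\widetilde w\|_{L^\infty}\le\Gamma h,\qquad\|\partial^\nu\widetilde W\|_{L^\infty}\le\Gamma h^{1-|\nu|}\quad(1\le|\nu|\le4),$$
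where $\Gamma$ depends on $K'$ but \emph{not on $N$}. At the initial time, $\|\widetilde w(0)\|_{H^k}\le Ch$.

\smallskip\noindent\emph{Step 4: conclusion.} By \eqref{time}, $e^{C_0(1+\Gamma)T}\le Ch^{-C_1}$ with $C_1$ independent of $N$. Choose $N$ with $N/2>C_1+8$. Then $d(T)\le h$ in Lemma \ref{lstab} for small $h$. So the exact solution with datum $\widetilde W(0)$ is smooth on $[0,T]$, and it stays within $h$ of $\widetilde W$ in $W^{1,\infty}$.

Uniformly in space, its perturbation therefore satisfies at time $T$
$$\omega=\partial_\xi\zeta_0+o(1),\qquad\e\cdot\nabla\beta=\sigma(1+\gamma m)\,\partial_\xi\Theta_0+o(1).$$
Take $y$ at a maximum point of $\chi e^{\mu T}$ and let $x$ vary. By the choice of $t_0$ and $I$, both leading terms are sinusoids of amplitude at least $cK'$, with $c>0$ independent of $K'$. The gradient of $W_*$ is bounded. Choosing $K'$ large thus gives $\|{\rm curl}\,u(T)\|_{L^\infty}\ge K$ and $\inf(1+\e\cdot\nabla b(T))\le-K$.

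Finally, take $h$ comparable to a small multiple of $\delta$. The bounds on $\widetilde w$ and on $T$ give the remaining assertions.\qed

\section{Appendix: quantization and determinants}

For $\chi\in C_c^\infty(G\times\R)$, the left quantization $\chi(y,\hat\eta)$ sends $e^{iny}$ to $\chi(y,hn)e^{iny}$. It extends to $L^2(G)$ by Fourier integrals or Fourier series; see \cite{zw}.

\begin{proposition}\label{quant}
For matrix-valued $\chi,\chi'\in C_c^\infty(G\times\R)$, as $h\to0$,
$$h\|\chi(y,\hat\eta)\|_{\HS}^2\to\frac1{2\pi}\iint\tr(\chi^*\chi),\qquad h\Tr\big(\chi(y,\hat\eta)\chi'(y,\hat\eta)\big)\to\frac1{2\pi}\iint\tr(\chi\chi').$$
\end{proposition}

\begin{proof}
The first relation is Plancherel's identity if $G=\R$, and the convergence of a Riemann sum if $G$ is a circle. By density, it reduces the second to scalar symbols $f_1(y)g_1(\eta)$ and $f_2(y)g_2(\eta)$. For $G=\R$, the trace multiplied by $h$ is then
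$$\frac1{(2\pi)^2}\iint\hat f_1(n)\hat f_2(-n)\,g_1(\eta)\,g_2(\eta+hn)\,dn\,d\eta ,$$
and dominated convergence applies. On the circle the integrals are replaced by sums.
\end{proof}

The following facts about the regularized determinant are in \cite[Chapter 9]{simon}.

\begin{proposition}\label{det}
The function $K\mapsto\det_2(I-K)$ is holomorphic on the space of Hilbert--Schmidt operators. It vanishes exactly when $1$ is an eigenvalue of $K$, and it satisfies $|\det_2(I-K)|\le\exp(\frac12\|K\|_{\HS}^2)$. If $\|K\|<1$, then $\det_2(I-K)=\exp\big(-\sum_{j\ge2}j^{-1}\Tr K^j\big)$.
\end{proposition}

\end{document}
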